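\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\co}{\mathsf{c}}
\newcommand{\hu}{\mathsf{h}}
\newcommand{\ACp}{\mathsf{AC}^0[\oplus]}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\polylog}{polylog}

\begin{document}

\title{Fourier growth of general $\F_2$-polynomials\\ and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
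We bound the level-$k$ Fourier $L_1$ norm, written $L_{1,k}$, of $\F_2$-polynomials with no assumption other than their degree. Bounds polynomial in the degree were known for structured classes such as symmetric and read-few polynomials. For general polynomials, the known bounds on $L_{1,2}$ were either exponential in the degree or polynomial in the number of variables.

We prove two results for every polynomial $p$ of degree $d$:
\begin{itemize}
\item $L_{1,2}(p)\le \Pr[p=1]\cdot O(d^5)$. Up to the exponent of $d$, this is the bound conjectured by Chattopadhyay, Hatami, Lovett and Tal.
\item $L_{1,k}(p)\le \Pr[p=1]\cdot(2^d-1)^k$ for all $k$. This proves a conjecture of Chattopadhyay, Hatami, Hosseini and Lovett.
\end{itemize}
The first result implies that Forrelation is hard for $\ACp$, and hence that $\mathsf{BQP}\not\subseteq\mathsf{PH}^{\oplus\mathsf{P}}$ relative to an oracle.
\end{abstract}

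\section{Introduction}

\subsection{Background: Fourier growth}

For $f\colon\{0,1\}^n\to\mathbb{R}$, let $\widehat f(S)=\E_x[f(x)(-1)^{\sum_{i\in S}x_i}]$ and
\[
L_{1,k}(f):=\sum_{|S|=k}|\widehat f(S)|.
\]
For a class of functions closed under restrictions, upper bounds on these sums yield pseudorandom generators \cite{CHHL,CHLT,CGLLS} and separations from quantum computation \cite{RT}. In both applications a bound at level $k=2$ is already enough.

\subsection{Motivation: two conjectures on $\F_2$-polynomials}

Throughout, $p$ is an $\F_2$-polynomial in $n$ variables of degree at most $d$, where $d\ge1$. We view it as a $\{0,1\}$-valued function.

\begin{conjecture}[\cite{CHLT}]\label{conj:two}
$L_{1,2}(p)=O(d^2)$.
\end{conjecture}

\begin{conjecture}[\cite{CHHL}]\label{conj:all}
$L_{1,k}(p)\le 2^{O(dk)}$ for every $k$.
\end{conjecture}

B\l{}asiok, Ivanov, Jin, Lee, Servedio and Viola \cite{BIJLSV} proposed the common strengthening $L_{1,k}(p)=O(d)^k$. They proved it for symmetric polynomials, and they proved the bound $O(k)^k(d\Delta)^{10k}$ for read-$\Delta$ polynomials. For arbitrary $p$, the known estimates were $L_{1,k}(p)\le(k2^{3d})^k$ \cite{CHHL}, together with $L_{1,1}(p)\le 4d$ and $L_{1,2}(p)=O(d\sqrt{n\log n})$ \cite{CHLT}. As a first target, \cite{BIJLSV} singled out the bound $L_{1,2}(p)\le n^{0.49}$ for $d=\polylog(n)$.

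\subsection{Our results: Fourier bounds for general $\F_2$-polynomials}

Our main theorem is a level-two bound that is polynomial in $d$ and independent of $n$.

\begin{theorem}\label{thm:two}
Every $\F_2$-polynomial $p$ of degree at most $d$ has $L_{1,2}(p)\le\Pr[p=1]\cdot O(d^5)$.
\end{theorem}

At level two this improves the bound $O((d\Delta)^{20})$ of \cite{BIJLSV} and removes the read-$\Delta$ hypothesis. Our second theorem covers all levels and proves Conjecture~\ref{conj:all}.

\begin{theorem}\label{thm:all}
Every $\F_2$-polynomial $p$ of degree at most $d$ has $L_{1,k}(p)\le\Pr[p=1]\cdot(2^d-1)^k$ for every $k$.
\end{theorem}

We do not obtain the exponent $2$ of Conjecture~\ref{conj:two}, which would be optimal \cite{BIJLSV}. A bound of $\poly(d)$ at any level $k\ge3$ also remains open.

\subsection{Applications of our results}

An $\ACp$ circuit of size $s\ge n$ and depth $h$ agrees with a polynomial of degree $O(\log s)^h$ on all but a $1/n^2$ fraction of inputs \cite{Raz}. Passing to this polynomial changes each Fourier coefficient by at most $1/n^2$, so Theorem~\ref{thm:two} gives the following.

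\begin{corollary}
Every $\ACp$ circuit of size $s\ge n$ and depth $h$ has $L_{1,2}\le O(\log s)^{5h}$.
\end{corollary}

For $n$ a power of two, Raz and Tal \cite{RT} defined a Forrelation distribution on $\{0,1\}^n$ that a one-query, $O(\log n)$-time quantum algorithm distinguishes from uniform with advantage $\Omega(1/\log n)$. On the other hand, every function in a restriction-closed class with $L_{1,2}\le t$, where $t\ge1$, has advantage at most $t\polylog(n)/\sqrt n$. (See \cite{CHLT,Wu} for this level-two form of their theorem.)

\begin{corollary}
Degree-$d$ polynomials distinguish the Forrelation distribution from uniform with advantage at most $d^5\polylog(n)/\sqrt n$. For quasipolynomial-size $\ACp$ circuits the advantage is at most $\polylog(n)/\sqrt n$.
\end{corollary}

The standard diagonalization used in \cite{RT}, with $\ACp$ in place of $\mathsf{AC}^0$, then gives an oracle relative to which $\mathsf{BQP}\not\subseteq\mathsf{PH}^{\oplus\mathsf{P}}$.

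\subsection{Related work}

The closest recent work is by Chattopadhyay, Hatami, Lee, Lovett, Tal and Viola \cite{CHLLTV}. They proved exponentially small correlation bounds for polynomials, and deduced the \emph{signed} bound $|\sum_{|S|=k}\widehat p(S)|\le O(d)^k$. This suffices for pseudorandom generators, and we claim no improvement to theirs. They left open the bound with absolute values inside the sum, and recorded $(k2^{3d})^k$ as the best general estimate. Signed bounds alone cannot give the Forrelation lower bound, because quantum query algorithms satisfy them too. The case $d=2$ of Conjecture~\ref{conj:all} is due to Becker, Slote, Volberg and Zhang \cite{BSVZ}.

\section{Our techniques}

The two proofs are independent.

\subsection{Level two (Theorem~\ref{thm:two}, Section~\ref{sec:two})}

Following Smolensky \cite{Smo}, we count points by counting dimensions of function spaces. As in \cite{CHLLTV} and the reformulation by Li \cite{Li}, we give weights to a basis of the space of all functions on the cube. This defines a \emph{filtration}. In those works the filtration is designed for a fixed hard function. Ours depends on $p$, and is chosen to minimize a submodular energy.

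The \emph{gap} of a variable $x_i$ measures how far multiplication by $x_i$ moves the filtration. Suppose that the filtration is invariant under multiplication by $p$. Then, wherever the gap is positive, it pairs dimensions over $\{p=1,x_i=0\}$ with dimensions over $\{p=1,x_i=1\}$, and these cancel. So $\widehat p(\{i,j\})$ has only two sources. Either the pairings for $i$ and $j$ are incompatible, or both gaps are small. Each source is measured by a nonnegative quantity, which is why we can handle absolute values.

We bound the incompatibility by comparing the minimizer with competitors obtained from it by multiplication by $x_j$. To bound the part where both gaps are small, we join our filtration to the degree filtration by a path of $O(d)$ minimizers. This part is empty for the degree filtration, and we show that it grows slowly along the path.

Several ideas here come from other areas. Submodular minimization over filtrations was developed by Hirai \cite{Hir}, and monotonicity of least minimizers is due to Topkis \cite{Top}. Optimizing the filtration was suggested by Langton's semistable reduction \cite{Lan}. Lemma~\ref{lem:stable} is modeled on the Bochner inequality for harmonic maps into buildings \cite{GS}, and Lemma~\ref{lem:step} on Caccioppoli's inequality. We prove everything that we need from these sources.

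\subsection{All levels (Theorem~\ref{thm:all}, Section~\ref{sec:all})}

We use the induction of \cite{CHHL}, which bounds the product of the coefficients on $S$ and $T$ using the coefficients on $S\triangle T$ of lower-degree polynomials. The difficulty is that $S$ and $T$ may overlap. We sample them in proportion to their contributions, and use entropy to account for the overlap one coordinate at a time.

\section{Preliminaries}

\paragraph{Filtrations.}
Let $V$ be the space of functions $\{0,1\}^n\to\F_4$. \emph{All dimensions are divided by $2^n$.} A basis $(b_a)$ of $V$ with real \emph{heights} $(\ell_a)$ defines the subspaces
\[
L^t:=\operatorname{span}\{b_a:\ell_a\ge t\},\qquad t\in\mathbb{R}.
\]
The family $L=(L^t)$ is a \emph{filtration}, and any basis that produces it is \emph{adapted} to $L$. We write $L\le M$ if $L^t\subseteq M^t$ for all $t$. The join $L\vee M$ and the meet $L\wedge M$ are the levelwise sum and intersection. The \emph{shift} $L+s$ adds $s$ to all heights. For an invertible linear map $g$, we set $(gL)^t=g(L^t)$. Filtrations inherit from subspaces the modular law and its standard consequence:
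\begin{align}
(X\vee Y)\wedge Z&=X\vee(Y\wedge Z)\qquad\text{if }X\le Z,\label{eq:mod}\\
X\wedge(Y\vee Z)&\le Z\vee\bigl(Y\wedge(X\vee Z)\bigr).\label{eq:mod2}
\end{align}

Given an ordered basis, the \emph{leading index} of a nonzero vector is the index of its last nonzero coordinate. A subspace $U$ has exactly $2^n\dim U$ leading indices. Define $\ini(L)\in\mathbb{R}^{2^n}$ so that the leading indices of $L^t$ are $\{a:\ini(L)_a\ge t\}$. Call the basis \emph{sorted for $M$} if it is adapted to $M$ with nonincreasing heights. In that case, replace each $b_a$ by a vector of $L^{\ini(L)_a}$ with leading index $a$. The result is adapted to both $L$ and $M$.

Thus any two filtrations have a common adapted basis. We write $\tr\phi(L,M)$ for the average of $\phi$ over the pairs of heights in such a basis. This is well defined, since the numbers $\dim(L^s\cap M^t)$ determine the distribution of the pairs. In the same way we define $\tr L$, $\langle L,M\rangle:=\tr(LM)$ and $\|L-M\|_q$, where we omit $q$ if $q=2$. Note that $\|L-M\|_\infty\le s$ means $M-s\le L\le M+s$. The word \emph{Lipschitz}, for a function of filtrations, always refers to $\|\cdot\|_1$. The \emph{excess} of $L$ over $M$ is
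\[
\ex(L,M):=\tr(L-M)_+=\tr(L\vee M)-\tr M=\tr L-\tr(L\wedge M).
\]

\begin{fact}\label{fact}
Let $\phi\colon\mathbb{R}\to\mathbb{R}$ be convex.
\begin{itemize}
\item[(a)] $\ex(L,M)$ is nondecreasing in $L$, nonincreasing in $M$, and obeys the triangle inequality. It does not increase if both arguments are joined, or both are met, with the same filtration.
\item[(b)] $\tr\phi(L-M)$ is submodular in the pair $(L,M)$. That is, its values at $(L\vee L',M\vee M')$ and $(L\wedge L',M\wedge M')$ sum to at most its values at $(L,M)$ and $(L',M')$.
\item[(c)] In any ordered basis, the average of $\phi(\ini(L)_a-\ini(M)_a)$ is at most $\tr\phi(L-M)$. Equality holds if the basis is sorted for $L$ or for $M$.
\item[(d)] If $\phi$ is $K$-Lipschitz on $[-s,s]$, then $L\mapsto\tr\phi(L-M)$ is $K$-Lipschitz on $\{\|L-M\|_\infty\le s\}$. Also, $L\mapsto\langle L,D\rangle-\langle L,D'\rangle$ is $\|D-D'\|_\infty$-Lipschitz.
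\item[(e)] $\|L_1-L_3\|^2+\|L_2-L_4\|^2\le\sum_{a=1}^4\|L_a-L_{a+1}\|^2$, where $L_5=L_1$.
\end{itemize}
\end{fact}

\begin{proof}
We have $\ex(L,M)=\int\dim((L^t+M^t)/M^t)\,dt$, and (a) holds for each $t$.

On a finite set, $\phi$ is an affine function plus a nonnegative combination of functions $(x-c)_+$. So it suffices to prove the inequalities in (b) and (c) for $\ex$. For (b), use $\tr(X\vee Y)+\tr(X\wedge Y)=\tr X+\tr Y$ and
\[
(L\wedge L')\vee(M\wedge M')\le(L\vee M)\wedge(L'\vee M').
\]
For (c), the leading indices of $L^t+M^t$ include those of both summands. The case of equality is the construction of the common basis.

The first part of (d) follows from (c), in a basis sorted for $M$. For the second part we may compare $L$ and $L'$ through their join, so assume $L\le L'$. By (b) with $\phi(x)=x^2$, the quantity $\langle L',D\rangle-\langle L,D\rangle$ is nondecreasing in $D$. Shifting $D$ by $s$ changes it by $s\|L'-L\|_1$, and the claim follows.

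For (e), average the heights of $L_1$ and $L_3$ in a common basis to get $M$, and sort this basis for $M$. By (c) and the parallelogram law, for $a\in\{2,4\}$,
\[
4\|L_a-M\|^2\le2\|L_a-L_1\|^2+2\|L_a-L_3\|^2-\|L_1-L_3\|^2.
\]
By (c) in a basis sorted for $L_2$, we have $\|L_2-L_4\|^2\le2\|L_2-M\|^2+2\|L_4-M\|^2$. Together these give (e).
\end{proof}

\paragraph{Cores, hulls and gaps.}
Fix $\omega\in\F_4\setminus\{0,1\}$. For a Boolean function $q$, let $g_q$ be multiplication by $1+(\omega-1)q$, and put $g_i:=g_{x_i}$. These maps commute. A filtration is $g_q$-invariant exactly when it is a direct sum of filtrations of the functions supported on $\{q=0\}$ and on $\{q=1\}$. The \emph{core} and \emph{hull} of $L$ in direction $i$ are
\[
\co_iL:=L\wedge g_iL,\qquad \hu_iL:=L\vee g_iL.
\]
Since $g_i^2$ is a linear combination of $g_i$ and the identity, these are the largest $g_i$-invariant filtration below $L$ and the smallest one above $L$. Note that $\co_i\co_jL=\co_j\co_iL$ and $\hu_j\co_iL\le\co_i\hu_jL$.

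Inside a trace, we call $\lambda_i(L):=\hu_iL-\co_iL=|L-g_iL|$ the \emph{gap}. For $\alpha\ge0$ define
\[
e_i^\alpha(L):=\tr(\lambda_i(L)-\alpha)_+=\ex(\hu_iL-\alpha,\co_iL),\qquad
\Pi_i^\alpha L:=\co_iL\wedge(\hu_iL-\alpha).
\]
The \emph{defect} of a function $\Phi$ is
\[
\delta\Phi(L,L'):=\Phi(L)+\Phi(L')-\Phi(L\vee L')-\Phi(L\wedge L').
\]
Fact~\ref{fact}(b) gives $\delta e_i^\alpha\ge0$. The next lemma turns a small defect into an approximate distributive law.

\begin{lemma}\label{lem:join}
$\ex\bigl(\Pi_i^\alpha(L\vee L'),\ \Pi_i^\alpha L\vee\Pi_i^\alpha L'\bigr)\le\delta e_i^\alpha(L,L')$.
\end{lemma}

\begin{proof}
Drop the indices, and let $\tau:=\tr(\hu L\wedge\hu L')-\tr\hu(L\wedge L')\ge0$. We have $\tr\Pi L=\tr\hu L-\alpha-e(L)$, and $\hu$ preserves joins. Hence
\[
\tr\Pi(L\vee L')+\tr\Pi(L\wedge L')=\tr(\Pi L\vee\Pi L')+\tr(\Pi L\wedge\Pi L')-\tau+\delta e(L,L').
\]
Since $\co$ preserves meets, Fact~\ref{fact}(a) gives $\tr(\Pi L\wedge\Pi L')\le\tr\Pi(L\wedge L')+\tau$. Finally, $\Pi(L\vee L')\ge\Pi L\vee\Pi L'$, so the excess in the lemma is the difference of their traces.
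\end{proof}

\section{$L_{1,2}$ bounds for general polynomials}\label{sec:two}

\begin{theorem}[Restatement of Theorem~\ref{thm:two}]
If $p$ has degree at most $d$, then $L_{1,2}(p)\le\Pr[p=1]\cdot O(d^5)$.
\end{theorem}

We first define the energy and the path of minimizers. All constants hidden by $O(\cdot)$ are absolute. Set
\[
m:=400d,\qquad\gamma:=20d,\qquad R:=40d.
\]
The \emph{degree filtration} $G$ gives the monomial $x^S$ the height $m(n/2-|S|)$. Thus $\tr G=0$ and $4\|G\|^2=nm^2$. In one variable the two heights are $\pm m/2$. The hull puts both at $m/2$, and the core puts both at $-m/2$. As $G$ is the tensor product of these one-variable filtrations,
\begin{equation}\label{eq:G}
\lambda_i(G)=m\qquad\text{and}\qquad\hu_i\co_jG=\co_i\co_jG+m\quad(i\ne j).
\end{equation}

Let $\psi(\lambda):=\tfrac12\lambda^2+m\lambda-\tfrac12m^2$. For filtrations $L$ and $D$, define
\begin{align*}
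E_i(L)&:=\tr\psi(\lambda_i(L)),& J(L)&:=\sum_iE_i(L)-4\|L\|^2,\\
\dev(L)&:=\sum_i\tr(\lambda_i(L)-m)^2,& J_D(L)&:=J(L)+8\|L-D\|^2.
\end{align*}
The functions $E_i$ and $J$ are invariant under every $g_q$. The function $\|L\|^2$ has zero defect, and $\|L-D\|^2$ is submodular. Therefore
\begin{equation}\label{eq:defect}
E_i=me_i^0+\int_0^\infty e_i^\alpha\,d\alpha-\frac{m^2}2
\qquad\text{and}\qquad
\delta J_D\ge\delta J=\sum_i\delta E_i\ge0.
\end{equation}
For $0\le r\le R$, let
\[
D_r:=G\vee(g_pG-dm+r\gamma/2),\qquad F_r:=\text{the least minimizer of }J_{D_r}.
\]

\begin{lemma}\label{lem:path}
The filtrations $F_r$ exist. We have $F_0=G$, and $F_R$ is $g_p$-invariant. Moreover $\|F_r-F_{r-1}\|_\infty\le\gamma$, all gaps of $F_r$ are at most $2m$, and each of $J(D_r)$, $\dev(D_r)$, $\dev(F_r)$ and $\|F_r-D_r\|^2$ is at most $O(d^4)$.
\end{lemma}

For $i\ne j$, the following quantity measures the part of $F$ where the $i$-gap is below $\alpha$ and the $j$-gap is below $\beta$:
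\[
\nu_{ij}(F;\alpha,\beta):=\ex\Bigl(\co_i\co_jF,\ (\co_i\co_jF-1)\vee(\hu_i\co_jF-\alpha)\vee(\hu_j\co_iF-\beta)\Bigr).
\]
Let $N(F,s):=\E\sum_{i\ne j}\nu_{ij}(F;\alpha,\beta)$, where $\alpha$ and $\beta$ are independent and uniform in $[s,s+50d]$.

\begin{lemma}\label{lem:step}
For $1\le r\le R$ and $1\le s\le49d$, we have $N(F_r,s)\le N(F_{r-1},s+1)+O(d^4)$.
\end{lemma}

\begin{lemma}\label{lem:coeff}
$L_{1,2}(p)\le N(F_R,2)+O(d^3)$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
The three lemmas give $L_{1,2}(p)\le N(G,R+2)+O(d^5)$. Every threshold in $N(G,R+2)$ is less than $m$, so $N(G,R+2)=0$ by \eqref{eq:G}.

To insert the factor $\Pr[p=1]$, we use the lemma in \cite[Appendix~A]{BIJLSV}. It states that if a class of $\pm1$-valued functions is closed under XOR of disjoint copies and has $L_{1,k}\le b^k$, then each member $f$ has $L_{1,k}(f)\le e(1-|\E f|)b^k$. Apply it to the functions $(-1)^p$ with $\deg p\le d$.
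\end{proof}

The rest of this section proves the three lemmas.

\subsection{Proof of Lemma~\ref{lem:path}}

We first show that every filtration $L$ satisfies
\begin{equation}\label{eq:lower}
J(L)\ge\tfrac12\dev(L)-4\|L-G\|^2.
\end{equation}
Order the monomials by degree and then lexicographically. This basis is sorted for $G$. Let $\ell:=\ini(L)$. If $v$ has leading monomial $x^S$ and $i\notin S$, then $x_iv$ has leading monomial $x^{S\cup\{i\}}$. Since $(\hu_iL)^t=L^t+x_iL^t$, the entries of $\ini(\hu_iL)$ at $S$ and at $S\cup\{i\}$ are both at least $\ell_S$. Hence
\[
\tr\lambda_i(L)=2(\tr\hu_iL-\tr L)\ge2^{1-n}\sum_{S\not\ni i}(\ell_S-\ell_{S\cup\{i\}}).
\]
Summing over $i$ gives $\sum_i\tr\lambda_i(L)\ge2^{1-n}\sum_S(n-2|S|)\ell_S=\frac4m\langle L,G\rangle$. Now \eqref{eq:lower} follows from $\psi(\lambda)=\frac12(\lambda-m)^2+2m\lambda-m^2$ and $nm^2=4\|G\|^2$.

\paragraph{Minimizers.}
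The space $V$ has finitely many bases. For each of them, $J_D$ is a continuous function of the heights that tends to infinity with $\|L\|$. So there is a minimizer $F(D)$ of least trace. By submodularity the minimizers are closed under meets, and thus $F(D)$ is the least one.

Suppose $D\le D'$, and write $F=F(D)$ and $F'=F(D')$. Fact~\ref{fact}(b) gives
\[
J_D(F\wedge F')+J_{D'}(F\vee F')\le J_D(F)+J_{D'}(F').
\]
So $F\wedge F'$ minimizes $J_D$, which forces $F\le F'$. Next, $J_{D+s}(L+2s)-J_D(L)$ does not depend on $L$, so $F(D+s)=F(D)+2s$. These two properties and the invariance of $J$ give, for all $D$ and $D'$,
\begin{equation}\label{eq:prox}
\|F(D)-F(D')\|_\infty\le2\|D-D'\|_\infty,\qquad F(g_qD)=g_qF(D).
\end{equation}

\paragraph{The path.}
The maps $g_p^{\pm1}$ raise degrees by at most $d$, so $\|g_pG-G\|_\infty\le dm$. This is our only use of the degree of $p$. It follows that $D_0=G$. Since $J(G)=0$, inequality \eqref{eq:lower} gives $F_0=G$. At the other end, $D_R=G\vee g_pG$ is $g_p$-invariant. We also have
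\[
\|D_r-D_{r-1}\|_\infty\le\gamma/2,\qquad\|D_r-g_iD_r\|_\infty\le m,\qquad\|D_r-G\|_\infty\le dm.
\]
By \eqref{eq:prox}, $F_R$ is $g_p$-invariant and the $F_r$ satisfy these three bounds with the right sides doubled. In particular $\|F_r-D_r\|^2=O(d^4)$.

Finally, write $D_r=G\vee H$ with $H=g_pG-s$ and $0\le s\le dm$. Then $J(H)=-4s^2\le0$. By minimality, submodularity and \eqref{eq:lower},
\[
J(F_r)\le J(D_r)\le-J(G\wedge H)\le4(2dm)^2=O(d^4).
\]
Applying \eqref{eq:lower} to $D_r$ and to $F_r$ bounds their deviations. \qed

\subsection{Cores and hulls are nearly optimal}

\begin{lemma}\label{lem:stable}
Let $F=F_r$ and $D=D_r$. There are $\eps_1,\dots,\eps_n\ge0$ with $\sum_j\eps_j=O(d^4)$ such that the following hold for each $j$.
\begin{itemize}
\item[(i)] $\sum_{i\ne j}\ex(\co_i\hu_jF,\hu_j\co_iF)\le\eps_j/m$.
\item[(ii)] Let $X$ be $\co_jF+s$ or $\hu_jF+s$ with $|s|\le m$, and let $\|D'-D\|_\infty\le m$. Then, whenever $\|L-X\|_\infty\le10m$,
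\[
J_{D'}(X)\le J_{D'}(L)+O(m)\|L-X\|_1+\eps_j.
\]
\end{itemize}
\end{lemma}

\paragraph{Proof idea.}
We replace $E_j$ by its directional derivative at $F$. The resulting function $\Gamma$ is still minimized at $F$. We then compute that it is almost as small at the core and at the hull.

\begin{proof}
Fix $j$, and write $g,\co,\hu,\lambda$ for $g_j,\co_j,\hu_j,\lambda_j(F)$. Define
\begin{align*}
A(L)&:=J_D(L)-E_j(L)-4\|L-F\|^2\\
&\phantom{:}=\sum_{i\ne j}E_i(L)-16\langle L,D\rangle+8\langle L,F\rangle+\text{const}.
\end{align*}
Optimality of $F$ among its shifts gives $\tr F=2\tr D$, so $A$ is invariant under shifts. The term $-\langle L,D\rangle$ is submodular. Also, $\langle\cdot,F\rangle$ has zero defect on any pair $L,L'$ such that $L,L',F$ have a common adapted basis. For such pairs,
\begin{equation}\label{eq:Asub}
\delta A(L,L')\ge\sum_{i\ne j}\delta E_i(L,L')\ge0.
\end{equation}

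\emph{Step 1: linearizing $E_j$.}
Let $\eta$ be the reciprocal of an integer. We will let $\eta\to0$ with everything else fixed. Let $t$ range over $\eta\mathbb{Z}\cap[-12m,12m)$. For $\|L-F\|_\infty\le12m$, put
\begin{align*}
\pi_tL&:=F\vee\bigl((L-t)\wedge(F+\eta)\bigr),\\
\Gamma(L)&:=A(L)-A(F)+\sum_t\bigl(E_j(\pi_tL)-E_j(F)\bigr).
\end{align*}
Let $L_t:=L\wedge(F+t)$. The filtrations $L_{t+\eta}$ and $F+t$ have meet $L_t$ and join $\pi_tL+t$. By \eqref{eq:Asub}, and then by $J_D(\pi_tL)\ge J_D(F)$,
\[
A(L_{t+\eta})-A(L_t)\ge A(\pi_tL)-A(F)\ge-\bigl(E_j(\pi_tL)-E_j(F)\bigr)-4\eta^2.
\]
The left side telescopes to $A(L)-A(F)$, so
\begin{equation}\label{eq:Gamma}
\Gamma(L)\ge-96m\eta.
\end{equation}

The maps $\pi_t$ are monotone, and $\sum_t\tr\pi_tL-\tr L$ is constant. Comparing $L$ and $L'$ through their join gives $\sum_t\|\pi_tL-\pi_tL'\|_1\le\|L-L'\|_1$. By Fact~\ref{fact}(d), both $E_j(L)$ and $\|L-F\|^2$ are $O(m)$-Lipschitz in our range. Hence $J_D-\Gamma$ is $O(m)$-Lipschitz, uniformly in $\eta$.

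\emph{Step 2: evaluating $\Gamma$ at the hull and the core.}
For $t<0$ we have $\pi_t\hu F=F+\eta$, and for $t\ge0$ we have $\pi_t\co F=F$. These terms contribute nothing to the sum in $\Gamma$. For $s\ge0$, the other terms lie between $g$-invariant filtrations:
\begin{gather*}
\co F\vee\bigl((\hu F-s)\wedge(\co F+\eta)\bigr)\ \le\ \pi_s\hu F\ \le\ \hu F,\\
\co F\ \le\ \pi_{-s-\eta}\co F-\eta\ \le\ (\hu F-\eta)\vee\bigl((\co F+s)\wedge\hu F\bigr).
\end{gather*}
In each line the outer filtrations differ by $\lambda-\min\{\eta,(\lambda-s)_+\}$, and they enclose the core and hull of the middle one. By \eqref{eq:defect} and Fact~\ref{fact}(a), the value of $E_j$ at the middle one is at most $\tr\psi(\lambda-\min\{\eta,(\lambda-s)_+\})$. The decrements add up to $\lambda$ as $s$ varies. So for $L=\hu F$ and for $L=\co F$, the sum in $\Gamma(L)$ is at most $-\tr[\lambda\psi'(\lambda)]+o(1)$.

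Next,
\[
A(g^{\pm1}F)-A(F)=8\|g^{\pm1}F-D\|^2-8\|F-D\|^2-4\|F-gF\|^2.
\]
Fact~\ref{fact}(e), applied to $(F,gF,gD,D)$, shows that the average over the two signs is at most $4\|D-gD\|^2$. Both pairs $(F,g^{\pm1}F)$ have join $\hu F$ and meet $\co F$. So \eqref{eq:Asub} yields
\begin{equation}\label{eq:bochner}
\Gamma(\hu F)+\Gamma(\co F)+\sum_{i\ne j}\delta E_i(F,gF)\le\eps_j+o(1),
\end{equation}
where
\[
\eps_j:=4\|D-g_jD\|^2-2\tr[\lambda\psi'(\lambda)].
\]

By \eqref{eq:Gamma} and \eqref{eq:bochner}, we have $0\le m\sum_{i\ne j}\delta e_i^0(F,gF)\le\eps_j$. Lemma~\ref{lem:join} with $\alpha=0$ now gives (i).

The same two inequalities give $\Gamma(X)\le\Gamma(L)+\eps_j+o(1)$ for $X\in\{\co F,\hu F\}$. Since $J_D-\Gamma$ is $O(m)$-Lipschitz, this proves (ii) for $s=0$ and $D'=D$. The general case follows because $L\mapsto J_{D'}(L+s)-J_D(L)$ is $O(m)$-Lipschitz, by Fact~\ref{fact}(d).

\emph{Step 3: summing over $j$.}
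Multiply all heights of $F$ by $a>0$. The derivative of $J_D$ at $a=1$ must vanish, so
\[
\sum_j\tr[\lambda_j(F)\psi'(\lambda_j(F))]=16\langle F,D\rangle-8\|F\|^2=8\|D\|^2-8\|F-D\|^2.
\]
Using $\lambda^2=\psi(\lambda)+\frac12(\lambda-m)^2$ and Lemma~\ref{lem:path}, we get
\[
\sum_j\eps_j=4J(D)+2\dev(D)+16\|F-D\|^2=O(d^4).\qedhere
\]
\end{proof}

\subsection{Proof of Lemma~\ref{lem:step}}\label{sec:step}

Let $F=F_r$ and $F'=F_{r-1}$. Everything up to and including \eqref{eq:first} also holds with $F'=F$, and we use that case in the next subsection. Let $\alpha,\beta$ be independent and uniform in $[s,s+50d]$, so that $\alpha+1,\beta+1\le100d$. For $i\ne j$ and an integer $t$, define
\begin{align*}
C&:=\co_i\co_jF,&C_t&:=\co_i\co_jF'+t,\\
P&:=\hu_i\co_jF-\alpha,&P_t&:=\hu_i\co_jF'-\alpha-1+t,\\
Q&:=\hu_j\co_iF-\beta,&Q_t&:=\hu_j\co_iF'-\beta-1+t,\\
K&:=(C-1)\vee P\vee Q,&K_t&:=C_{t-1}\vee P_t\vee Q_t.
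\end{align*}
Our task is to compare $\ex(C,K)=\nu_{ij}(F;\alpha,\beta)$ with $\ex(C_0,K_0)=\nu_{ij}(F';\alpha+1,\beta+1)$.

For filtrations $L,M$ that depend on $(i,j,\alpha,\beta)$, write
\[
L\preceq M\qquad\text{if}\qquad\E\sum_{i\ne j}\ex(L,M)=O(d^3).
\]
By Fact~\ref{fact}(a), we may chain a bounded number of these relations, and we may join or meet both sides with the same filtration. Lemma~\ref{lem:stable}(i) says that
\begin{equation}\label{eq:commute}
\co_i\hu_jF\preceq\hu_j\co_iF.
\end{equation}
The same holds for $F'$, and with $i$ and $j$ exchanged. In the next two claims we fix $|t|\le\gamma$; the constants do not depend on $t$.

\begin{claim}\label{claim:exchange}
Let $W$ be either $\hu_jF'-\beta-1+t$ or $\hu_jF-\beta-3\gamma$, and let $B:=C_{t-1}\vee\co_iW$. Then
\[
C\wedge(P_t\vee B)\preceq(C\wedge P)\vee B.
\]
\end{claim}

\begin{proof}
Let $X:=\co_jF$ and $Y:=\co_jF'+t-1$. Then $C=\co_iX$, $C_{t-1}=\co_iY$ and $P_t=\hu_iY-\alpha$. By \eqref{eq:mod2},
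\[
C\wedge(P_t\vee B)\le B\vee\bigl(P_t\wedge(C\vee B)\bigr)\le B\vee\Pi_i^\alpha(X\vee Y\vee W).
\]
Also $\Pi_i^\alpha X=C\wedge P$, while $\Pi_i^\alpha Y$ and $\Pi_i^\alpha W$ lie below $B$. By two applications of Lemma~\ref{lem:join}, the excess that we need to bound is at most
\[
\delta e_i^\alpha(X,W)+\delta e_i^\alpha(X\vee W,Y).
\]
The filtrations $X,Y,W$ do not depend on $i$ or $\alpha$. Fix $j$ and $\beta$, sum over $i$, and integrate over $\alpha$. By \eqref{eq:defect}, with $D=D_r$, the result is at most $\delta J_D(X,W)+\delta J_D(X\vee W,Y)$. This equals
\begin{equation}\label{eq:three}
\begin{split}
\bigl[J_D(X)-J_D(X\wedge W)\bigr]&+\bigl[J_D(Y)-J_D(Y\wedge(X\vee W))\bigr]\\
&+\bigl[J_D(W)-J_D(X\vee Y\vee W)\bigr].
\end{split}
\end{equation}
All filtrations here are within $4m$ of $F$ in $\|\cdot\|_\infty$. In each bracket the two arguments are within $\ex(X\vee Y,W)$ of each other in $\|\cdot\|_1$.

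Let $F^*\in\{F,F'\}$ be the filtration used to define $W$. Then $X\vee Y\le\co_jF^*+2\gamma$ and $W\ge\hu_jF^*-100d-3\gamma$. Since $100d+5\gamma=m/2$,
\[
\ex(X\vee Y,W)\le\tr\bigl(m/2-\lambda_j(F^*)\bigr)_+\le\frac1m\tr\bigl(\lambda_j(F^*)-m\bigr)^2.
\]
Each of $X,Y,W$ is a shifted core or hull, so Lemma~\ref{lem:stable}(ii) applies to all three brackets. Let $\eps_j$ and $\eps_j'$ be its errors for $F$ and $F'$. Then \eqref{eq:three} is
\[
O\bigl(\eps_j+\eps_j'+\tr(\lambda_j(F^*)-m)^2\bigr).
\]
The sum over $j$ is $O(d^4)$. As $\alpha$ has density $1/(50d)$, the expected total excess is $O(d^3)$.
\end{proof}

Take the first choice of $W$. Then $Q_t\le\co_iW\preceq Q_t$ by \eqref{eq:commute}, so the claim gives $C\wedge K_t\preceq(C\wedge P)\vee Q_t\vee C_{t-1}$. Meeting both sides with $C$ and using \eqref{eq:mod}, we obtain
\begin{equation}\label{eq:first}
C\wedge K_t\preceq(C\wedge P)\vee\bigl(C\wedge(Q_t\vee C_{t-1})\bigr).
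\end{equation}
This exchanges $P_t$ for $P$. To exchange $Q_t$ for $Q$ as well, set
\[
O_*:=(P\vee Q)-3\gamma,\qquad\overline C:=C\vee O_*,\qquad Z_t:=\overline C\wedge C_t.
\]

\begin{claim}\label{claim:both}
$\overline C\wedge K_t\preceq K\vee Z_{t-1}$.
\end{claim}

\begin{proof}
Apply Claim~\ref{claim:exchange} with $(i,\alpha)$ and $(j,\beta)$ exchanged and with its second choice of $W$, which is now $\hu_iF-\alpha-3\gamma$. By \eqref{eq:commute} we have $\co_jW\preceq P-3\gamma\le O_*$. Hence
\[
C\wedge(Q_t\vee C_{t-1})\preceq(C\wedge Q)\vee O_*\vee C_{t-1}.
\]
Meet both sides with $\overline C$. The left side is unchanged. By \eqref{eq:mod}, the right side becomes $(C\wedge Q)\vee O_*\vee Z_{t-1}$, which lies below $K\vee Z_{t-1}$. Together with \eqref{eq:first}, this gives $C\wedge K_t\preceq K\vee Z_{t-1}$.

Finally, $O_*\le K_t$, because $\|F-F'\|_\infty\le\gamma$ and $t\ge-\gamma$. So $\overline C\wedge K_t=O_*\vee(C\wedge K_t)$ by \eqref{eq:mod}. Since $O_*\le K$, the claim follows.
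\end{proof}

It remains to count dimensions. The $Z_t$ are nondecreasing in $t$, with $Z_{-\gamma-1}\le C-1\le K$ and $Z_\gamma\ge C$. Telescoping $\tr(K\vee Z_t)$ gives
\begin{equation}\label{eq:count1}
\ex(C,K)\le\sum_{t=-\gamma}^{\gamma}\ex(Z_t,K\vee Z_{t-1}).
\end{equation}
The filtrations $Z_t-t=(\overline C-t)\wedge C_0$ are nonincreasing in $t$ and lie below $C_0$. Telescope $\tr(K_0\vee(Z_t-t))$, and shift the $t$-th term by $t$. This gives
\begin{equation}\label{eq:count2}
\ex(C_0,K_0)\ge\sum_{t=-\gamma}^{\gamma}\ex\bigl(Z_t,K_t\vee(Z_{t+1}-1)\bigr)=\sum_{t=-\gamma}^{\gamma}\ex(Z_t,T_t),
\end{equation}
where $T_t:=Z_t\wedge(K_t\vee(Z_{t+1}-1))$.

Since $Z_{t+1}-1\le Z_t$, the modular law gives $T_t=(Z_t\wedge K_t)\vee(Z_{t+1}-1)$. Here $Z_{t+1}-1\le\overline C-1\le K$, so Claim~\ref{claim:both} implies $T_t\preceq K\vee Z_{t-1}$. By the triangle inequality, the $t$-th term of \eqref{eq:count1} exceeds the $t$-th term of \eqref{eq:count2} by at most $\ex(T_t,K\vee Z_{t-1})$. After summing over $i\ne j$ and taking expectations, each of the $2\gamma+1$ errors is $O(d^3)$. \qed

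\subsection{Proof of Lemma~\ref{lem:coeff}}

Let $F=F_R$ and fix $i\ne j$. Let $V_{ab}$ be the space of functions supported on $\{p=1,x_i=a,x_j=b\}$. A filtration $L$ that is invariant under $g_p$, $g_i$ and $g_j$ has a direct summand on each $V_{ab}$. For such $L$, define
\[
\sigma(L):=2^{-n}\sum_{a,b\in\{0,1\}}(-1)^{a+b}\cdot(\text{the sum of the heights of $L$ on $V_{ab}$}).
\]
Then $\sigma(L)-\sigma(L-1)=\widehat p(\{i,j\})$. If $M\le L$ are both invariant, then $|\sigma(L)-\sigma(M)|\le\ex(L,M)$. The next claim is the source of all cancellation in the proof.

\begin{claim}\label{claim:balance}
Let $L$ and $M$ be invariant under $g_p$ and $g_i$, with $L-1\le M\le L$. Then $\sigma(\co_jM\vee\Pi_j^1L)=\sigma(\co_jM)$.
\end{claim}

\begin{proof}
Fix $a$ and a level $t$, and work in $V_{a0}\oplus V_{a1}$, writing $v=v_0+v_1$. Let
\[
T:=\{v\in(L-1)^t:\ v_0,v_1\in L^t\}.
\]
Since $(L-1)^t\subseteq L^t$, each of the conditions $v_0\in L^t$ and $v_1\in L^t$ implies the other. So the part of $(\Pi_j^1L)^t$ in $V_{ab}$ is $\{v_b:v\in T\}$. The part of $(\co_jM)^t$ in $V_{ab}$ is $M^t\cap V_{ab}$. Joining with $\Pi_j^1L$ therefore increases the dimension of this part by
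\[
\dim T-\dim\{v\in T:v_b\in M^t\}.
\]
As $T\subseteq M^t$, this is the same for $b=0$ and $b=1$. Integrating over $t$ proves the claim.
\end{proof}

Let $C=\co_i\co_jF$, and define
\[
U:=C\wedge(\hu_i\co_jF-1),\qquad
\widetilde U:=C\wedge(\co_j\hu_iF-1),\qquad
U':=C\wedge(\hu_j\co_iF-1).
\]
All three lie between $C-1$ and $C$, and $U\le\widetilde U\preceq U$ by \eqref{eq:commute}.

Claim~\ref{claim:balance} with $L=\co_iF$ and $M=\Pi_i^1F$ gives $\sigma(\widetilde U\vee U')=\sigma(\widetilde U)$. With $i$ and $j$ exchanged, $L=\co_jF$ and $M=L-1$, it gives $\sigma(U)=\sigma(C-1)$. Hence
\[
\widehat p(\{i,j\})=\bigl[\sigma(C)-\sigma(\widetilde U\vee U')\bigr]+\bigl[\sigma(\widetilde U)-\sigma(U)\bigr],
\]
and so
\[
|\widehat p(\{i,j\})|\le\ex(C,U\vee U')+\ex(\widetilde U,U).
\]
The last term sums to $O(d^3)$ over $i\ne j$.

For the first term, use the notation of Section~\ref{sec:step} with $F'=F$, $s=1$ and $t=0$. By \eqref{eq:first}, the modular law, and $\alpha,\beta\ge1$,
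\[
C\wedge K_0\preceq(C\wedge P)\vee(C\wedge Q_0)\vee(C-1)\le U\vee U'.
\]
Since $\ex(C,C\wedge K_0)=\nu_{ij}(F;\alpha+1,\beta+1)$, the triangle inequality gives
\[
\sum_{i\ne j}\ex(C,U\vee U')\le N(F,2)+O(d^3).
\]
This proves the lemma and completes the proof of Theorem~\ref{thm:two}. \qed

\section{$L_{1,k}$ bounds for general polynomials}\label{sec:all}

\begin{theorem}[Sharper version of Theorem~\ref{thm:all}]
Let $p$ have degree at most $d$, let $f=(-1)^p$, and let $\rho=1/(2^d-1)$. Then
\[
Z:=\sum_{S\subseteq[n]}\rho^{|S|}|\widehat f(S)|\le1.
\]
\end{theorem}

Theorem~\ref{thm:all} follows, because for $k\ge1$ we get
\[
L_{1,k}(p)=\tfrac12L_{1,k}(f)\le\tfrac12\bigl(1-|\widehat f(\emptyset)|\bigr)\rho^{-k}\le\Pr[p=1]\cdot\rho^{-k}.
\]

\begin{proof}
We use induction on $d$. If $d=1$, then $f$ is a character up to sign and $Z=1$.

Let $d\ge2$, and let $\rho':=1/(2^{d-1}-1)=2\rho/(1-\rho)$. For each $y$, the function $f_y(x):=f(x)f(x+y)$ is $(-1)^q$ for a polynomial $q$ of degree at most $d-1$. Put $w(U):=\E_y|\widehat{f_y}(U)|$. By induction, $\sum_U(\rho')^{|U|}w(U)\le1$. Moreover,
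\[
|\widehat f(S)\widehat f(T)|=\Bigl|\E_y\bigl[(-1)^{\sum_{i\in T}y_i}\widehat{f_y}(S\triangle T)\bigr]\Bigr|\le w(S\triangle T).
\]

Draw $S$ and $T$ independently from the distribution $\rho^{|S|}|\widehat f(S)|/Z$, and let $U=S\triangle T$. Write $H$ for entropy with natural logarithms. The definition of the distribution and Jensen's inequality give, respectively,
\begin{align*}
2\ln Z&\le H(S,T)+\E\ln w(U)+2\E|S|\ln\rho,\\
0&\ge H(U)+\E\ln w(U)+\E|U|\ln\rho'.
\end{align*}
Let $S_i$ and $U_i$ be the indicators of $i\in S$ and $i\in U$. Subtracting, and using $H(S,T)-H(U)=H(S\mid U)\le\sum_iH(S_i\mid U_i)$, we obtain
\[
2\ln Z\le\sum_i\bigl(H(S_i\mid U_i)+2\E[S_i]\ln\rho-\E[U_i]\ln\rho'\bigr).
\]
Fix $i$, and let $\pi:=\E[S_i]$ and $a:=\pi^2+(1-\pi)^2\le1$. The $i$-th term equals
\[
2\pi(1-\pi)\ln(1-\rho)+(1-\pi)^2\ln\frac{a}{(1-\pi)^2}+2\pi^2\ln\frac{\rho\sqrt a}{\pi},
\]
where a summand with zero coefficient is read as zero. By $\ln x\le x-1$, this is at most
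\[
-2\rho\pi(1-\pi)+\pi^2+(2\rho\pi-2\pi^2)=(2\rho-1)\pi^2\le0.
\]
Therefore $Z\le1$.
\end{proof}

\end{document}
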